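\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\DeclareMathOperator{\tr}{tr}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\cR{\mathcal R}\def\cT{\mathcal T}
\def\cU{\mathcal U}\def\cX{\mathcal X}
\def\E{\mathbf E}\def\e{\mathbf e}
\def\bu{\mathbf u}\def\bv{\mathbf v}\def\bx{\mathbf x}\def\by{\mathbf y}
\def\F{\mathbb F}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\eps{\varepsilon}

\begin{document}

\title{The average rank in Ulmer's family of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
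We show that the curves $y^2+xy=x^3-t^d$ over $\F_q(t)$ with $d\le X$ have
average rank $X\exp\bigl(-\log X/(\log\log X)^{1+o(1)}\bigr)$.
Pomerance and Shparlinski had obtained the lower bound $X^\alpha$ for some
$\alpha>1/2$, and $X^{1-o(1)}$ under the Elliott--Halberstam conjecture.
The main step is a lower bound for the number of primes $r$ in a fixed
residue class for which $r-1$ has only very small prime factors.
\end{abstract}

\section{Introduction}

\subsection{Background}

Let $q$ be a power of a prime $p$, and write $R_q(d)$ for the rank over
$\F_q(t)$ of the elliptic curve
$$
\E_d:\quad y^2+xy=x^3-t^d .
$$
For $e$ coprime to $q$, let $\ell_q(e)$ be the order of $q$ modulo $e$.
Let $\cU_p$ consist of the divisors of the numbers $p^n+1$, $n\ge1$.
By a theorem of Ulmer~\cite[Theorem~9.2]{Ulm},
\begin{equation}\label{eq:Ulmer}
-4~\le~R_q(d)-\sum_{e\mid d}\frac{\varphi(e)}{\ell_q(e)}~\le~0
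\qquad(d\in\cU_p).
\end{equation}

The average rank of all elliptic curves over $\F_q(t)$ is bounded, at least
for $p\ge5$, by Brumer~\cite{Bru}. In contrast, Pomerance and
Shparlinski~\cite[Theorem~1]{PS} deduced from~\eqref{eq:Ulmer} that the mean
of $R_q(d)$ over $d\le x$ is eventually at least $x^\alpha$, with an absolute
$\alpha>1/2$. Under the Elliott--Halberstam conjecture they obtained every
$\alpha<1$. They also proved that the mean over the $d\le x$ lying in $\cU_p$
is at most $x^{1-\log_3x/(2\log_2x)}$, where $\log_\nu$ is the $\nu$-fold
iterated logarithm, and they conjectured that this remains true without the
factor~2. Their lower bound was carried over to another family by
Griffon~\cite{Gri}.

That lower bound comes from a construction of Erd\H os~\cite{Erd}. It needs
many primes $r$ for which $\ell_p(r)$ is even and the largest prime factor
$P(r-1)$ of $r-1$ is small. Without the first condition, Baker and
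Harman~\cite{BH} and Lichtman~\cite{Lic1} reached $P(r-1)\le r^{0.2961}$ and
$r^{0.2844}$, respectively. Recently OpenAI~\cite{OA1,OA2} reached $r^\delta$
for every fixed $\delta>0$, with an asymptotic formula in~\cite{OA2}. As
stated, these theorems do not control $\ell_p(r)$, nor do they let $\delta$
tend to~0 at a specified rate. In the related problem of counting Carmichael
numbers, Granville~\cite{Gra} reports that a direct quantification
of~\cite{OA2} would give the exponent $1-O(\log_5x/\log_4x)$.

\subsection{Our results}

We prove a lower bound of nearly the same shape as the upper bound
of~\cite{PS}, and we extend that upper bound to all $d$.

\begin{theorem}\label{thm:Average}
There is an absolute constant $A$ with the following property. If $\F_q$ has
characteristic $p$ and $x$ is large in terms of $p$, then
\begin{equation}\label{eq:lower}
\frac1x\sum_{\substack{d\le x\\ d\in\cU_p}}R_q(d)~\ge~
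x^{1-A(\log_3x)^4/(\log_2x\,\log_4x)} .
\end{equation}
If $x$ is large in terms of $q$, then
\begin{equation}\label{eq:upper}
\frac1x\sum_{d\le x}R_q(d)~\le~x^{1-\log_3x/(2\log_2x)} .
\end{equation}
\end{theorem}

Hence for every fixed $q$ the average rank, taken over all $d\le x$ or over
those in $\cU_p$, is
$$
x\exp\left(-\frac{\log x}{(\log\log x)^{1+o(1)}}\right).
$$
In particular every $\alpha<1$ is admissible, and this is best possible.
We do not settle the conjecture about the factor~2, and a gap remains between
the powers of $\log_3x$ in~\eqref{eq:lower} and~\eqref{eq:upper}.

Most of the paper is spent on the following result, from
which~\eqref{eq:lower} is derived.

\begin{theorem}\label{thm:Primes}
There is an absolute constant $A_0$ with the following property. Let $a_0$
and $k_0$ be coprime positive integers, let $z$ be large in terms of $k_0$,
and put
$$
y(z)~=~\exp\left(A_0\,(\log_2z)^2\sqrt{\frac{\log z}{\log_3z}}\,\right).
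$$
Then at least $z/y(z)$ primes $r\le z$ satisfy $r\equiv a_0\pmod{k_0}$ and
$P(r-1)\le y(z)$.
\end{theorem}

The proofs use one recent theorem: no Dirichlet $L$-function vanishes in
$\Re s>7/8$. This is due to OpenAI~\cite{OA3}; see also
Liu~\cite[Corollary~14.1]{Liu}. It is not needed for~\eqref{eq:upper}.

We use no theorem of~\cite{OA1,OA2}, but the plan of our bilinear estimate is
taken from~\cite{OA2}. There, Cauchy's inequality leads to a determinant
equation, the equation is padded with a common factor, divisibility by a prime
is modelled by a random line, and the minor arcs are treated through a high
trace. That paper builds on Helfgott and Radziwi\l\l~\cite{HR} and
Pilatte~\cite{Pil}; see~\cite{Lic2} for another application of its method.
It saves a fixed power of $\log z$, whereas we need to save
$\exp\bigl((\log z)^{1/2+o(1)}\bigr)$. To this end we use multipliers $cl$ whose
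two factors play separate roles. The factor $c$ has very small prime factors
and serves only to make a certain graph have large degree. Its shape is
borrowed from the sets with large gcd sums of Bondarenko and Seip~\cite{BS}.
The factor $l$ is a single large prime and supplies all the randomness. This
lets us bound the trace by the matrix Chernoff inequality.

\section{Preparations}

\subsection{Notation}

The letters $l$, $p$ and $r$ stand for primes. As usual, $\varphi$, $\mu$,
$\Lambda$ and $\tau$ are the Euler, M\"obius, von Mangoldt and divisor
functions. We put $\e(t)=e^{2\pi it}$, and $m\sim M$ means $M<m\le2M$.

The operator norm of a matrix $T$ is $\|T\|$. Row and column sums are always
sums of absolute values. By Schur's test, $\|T\|^2$ is at most the largest row
sum times the largest column sum.

Throughout, $k_0$ is fixed, $z$ is large, and $\cL=\log z$. Implied constants
may depend on $k_0$, except that those in exponents, and those in the symbol
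$\asymp$, are absolute.

\subsection{The zero-free half-plane and its applications}

\begin{lemma}\label{lem:QRH}
Let $\chi$ be a character modulo $k$, and let $\delta_\chi$ be $1$ if $\chi$
is principal and $0$ otherwise. For $v\ge2$, real $t$ and any integer $a$,
\begin{gather*}
\sum_{l\le v}\chi(l)l^{-it}=\delta_\chi\int_2^v\frac{s^{-it}}{\log s}\,ds
+O\bigl(v^{8/9}\log^2(k(2+|t|))\bigr),\\
\sum_{m\le v,\ m\equiv a\ (\mathrm{mod}\ k)}\mu(m)\ll kv^{8/9}.
\end{gather*}
\end{lemma}

\begin{proof}
There are no zeros in $\Re s>7/8$ by~\cite{OA3}. The classical arguments
(see~\cite[Chapter~5]{IK}) then give, for $\Re s\ge0.88$ and any $\delta>0$,
$$
\frac{L'}{L}(s,\chi)+\frac{\delta_\chi}{s-1}\ll\log(k(2+|\Im s|)),\qquad
\frac1{L(s,\chi)}\ll_\delta(k(2+|\Im s|))^\delta .
$$
Apply Perron's formula, truncated at height $v$, and partial summation. In the
second sum, first remove the factor $\gcd(a,k)$ from $m$ and then use
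characters modulo $k$.
\end{proof}

\begin{lemma}\label{lem:series}
Let $V=z^{1/30}$, let $k\le z^2$ be even, and let $e\le V$ be coprime to $k$.
Then
$$
\sum_{\substack{d\le V\\ \gcd(d,k)=1}}\frac{\mu(d)}{\varphi(de)}
\ll\frac{V^{-1/10}}{\varphi(e)},\qquad
-\sum_{\substack{d\le V\\ \gcd(d,k)=1}}\frac{\mu(d)\log d}{\varphi(d)}\ge1.3 .
$$
\end{lemma}

\begin{proof}
The Dirichlet series of $\mu(d)\varphi(e)/\varphi(de)$, over $d$ coprime to
$k$, is $G_e(s)/\zeta(1+s)$, where
$$
G_e(s)=\prod_{r\mid k}\frac1{1-r^{-1-s}}
\prod_{r\nmid ke}\frac{1-r^{-s}/(r-1)}{1-r^{-1-s}} .
$$
In $\Re s\ge-1/9$ this product is holomorphic and at most $z^{o(1)}$.
Perron's formula gives the first estimate. It also shows that the second
expression is $G_1(0)+O(V^{-1/10})$. Finally,
$G_1(0)\ge2\prod_{r>2}(1-(r-1)^{-2})>1.32$.
\end{proof}

\subsection{Lattices and unimodular matrices}\label{sec:lattices}

Let $\Gamma$ be a plane lattice and $\cK$ a parallelogram centred at the
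origin, with successive minima $\lambda_1\le\lambda_2$. We use the following
standard facts. One has
$\lambda_1\lambda_2\asymp\det\Gamma/\operatorname{area}\cK$. There is a basis
of $\Gamma$, called reduced, whose $i$th vector lies in $\lambda_i\cK$. In this
basis the $i$th coordinate of any point of $\cK$ is $O(1/\lambda_i)$. Hence a
coset of $\Gamma$ has $O((1+1/\lambda_1)(1+1/\lambda_2))$ points in $\cK$.

Let $\cG(U_1,N_1)$ be the set of matrices
$\left(\begin{smallmatrix}u_1&u_2\\ s_1&s_2\end{smallmatrix}\right)
\in\mathrm{SL}_2(\Z)$ with $|u_2|\le u_1\le U_1$ and $1\le s_1\le N_1$.

\begin{lemma}\label{lem:rows}
If $\gcd(a_1,a_2,k)=1$, then the number of matrices in $\cG(U_1,N_1)$ with
$(u_1,u_2)\equiv(a_1,a_2)\pmod k$ is
$$
\frac{2U_1N_1}{k^2}\sum_{\gcd(d,k)=1}\frac{\mu(d)}{d^2}
+O\bigl((N_1+U_1^{3/2})U_1^{o(1)}\bigr)
$$
as $U_1\to\infty$, uniformly in the other parameters.
\end{lemma}

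\begin{proof}
Fix $u_1=u$. We count pairs with $u_2s_1\equiv-1\pmod u$. If $u_2$ has inverse
$\overline{u_2}$ modulo $u$, the number of $s_1$ is
$$
\lfloor N_1\rfloor/u+\sum_{0<|j|\le u/2}b_j\,\e(j\overline{u_2}/u),
$$
where the $b_j\ll1/|j|$ do not depend on $u_2$. Detect $u_2\equiv a_2\pmod k$
by additive characters, complete the sum over $u_2$, and use Weil's bound for
Kloosterman sums~\cite[Corollary~11.12]{IK}. The sum of
$\e(j\overline{u_2}/u)$ is then $\ll\gcd(j,u)^{1/2}u^{1/2}\tau(u)\log2u$. So
these terms contribute at most $U_1^{3/2+o(1)}$ in all. For
$u\equiv a_1\pmod k$, the number of available $u_2$ is
$$
\sum_{d\mid u,\ \gcd(d,k)=1}\mu(d)\left(\frac{2u}{dk}+O(1)\right).
$$
Multiplying by $\lfloor N_1\rfloor/u$ and summing over these $u$ gives the
lemma.
\end{proof}

\subsection{Random submatrices}

The next lemma is a block version of familiar bounds for random submatrices;
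compare~\cite{RV}.

\begin{lemma}\label{lem:random}
Let $T$ have at most $n$ rows and at most $n$ columns. Let the rows be
partitioned into blocks and the blocks into families, and likewise the columns.
From each family select at most one block, independently, each block having
probability at most $\delta$. Let $T^\circ$ be the resulting submatrix. Suppose
that each block of rows and each block of columns of $T$ has norm at most
$\rho_1$, and that the intersection of a row block with a column block has norm
at most $\rho_2$. Then for $\sigma\ge e^2$,
$$
\|T^\circ\|^2\le\sigma^2\bigl(\delta^2\|T\|^2+2\delta\rho_1^2+\rho_2^2\bigr)
$$
outside an event of probability at most $3n^2e^{-\sigma}$.
\end{lemma}

\begin{proof}
Let $X_i$ be independent positive semidefinite matrices of order at most $n$,
with $\|X_i\|\le b$, and let $a$ be the norm of the expectation of $\sum X_i$.
The matrix Chernoff inequality~\cite[Theorem~1.1]{Tro} implies that for $t>a$
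the probability of $\|\sum X_i\|\ge t$ is at most $n(ea/t)^{t/b}$. Thus
$\|\sum X_i\|\le\sigma(a+b)$, except with probability at most $ne^{-\sigma}$.

Let $\Pi$ be the projection onto the selected columns. Then $T\Pi T^*$ is such
a sum, with $a\le\delta\|T\|^2$ and $b=\rho_1^2$. So we may assume that
$\|T\Pi\|^2\le\sigma(\delta\|T\|^2+\rho_1^2)$. In the same way, we may assume
that every row block of $T\Pi$ has squared norm at most
$\sigma(\delta\rho_1^2+\rho_2^2)$. Now fix $\Pi$ and apply the inequality to the
selection of rows. It has been used at most $n+2$ times.
\end{proof}

\subsection{The multipliers and a mean square estimate}

Let $\eps>0$ be a small absolute constant, to be fixed in
Section~\ref{sec:minor}. Put $w=\lfloor\eps\cL\rfloor$ and $J=w/\log w$. For
$1\le i\le\log w$, let $\cP_i$ be the set of primes in $(2^{i-1}w,2^iw]$, and put
$$
\pi_i=\#\cP_i,\qquad
J_i=\left\lfloor\frac{J}{i^2\log_2w}\right\rfloor,\qquad
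K_i=\left\lfloor e^{-6}\sqrt{\frac{J_i}{\log w}}\right\rfloor .
$$
All these primes are below $w^2$, and $2^iJ/4\le\pi_i\le2^iJ$ by the prime
number theorem. We have $K_i=o(J_i)$ and $J_i=o(\pi_i)$ uniformly, and
\begin{equation}\label{eq:K}
K:=\sum_iK_i=(e^{-6}+o(1))\frac{\sqrt{w\log_2w}}{\log w},\qquad
\sum_i\frac{K_i^2}{\pi_i}=o(1).
\end{equation}
Define the integers
$$
Z=\prod_i(2^iw)^{K_i},\qquad Q=Z^3,\qquad L=Z^{200},\qquad H=L/Q^2 .
$$
Then $w^K\le Z\le w^{2K}$, so $L=e^{o(J)}$. Also $e^J=z^{o(1)}$ and
$\cL=e^{o(K)}$. Let $\cQ$ be the set of primes $l\sim L$ with
$l\equiv1\pmod{k_0}$.

A squarefree integer has \emph{type} $(k_i)$ if it is a product of $k_i$
primes from each $\cP_i$. Let $\cC_0$ be the set of integers of type $(K_i)$;
they lie in $(2^{-K}Z,Z]$. By the pigeonhole principle there are $C$ with
$2^{-K}Z\le C\le Z$ and a set $\cC\subset\cC_0$ with $\#\cC\ge\#\cC_0/\cL$, such
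that the members $c$ of $\cC$ satisfy $c\sim C$ and lie in a single reduced
class modulo $k_0$. Put
$$
S=\frac{(\#\cC)^2}{C},\qquad
\Theta=\prod_i\left(\frac{2\pi_i}{J_i}\right)^{K_i},\qquad
\Xi=\prod_i\frac{(2J_i\pi_i)^{K_i}}{K_i!^2}.
$$
By~\eqref{eq:K} we have $\#\cC_0\ge\frac12\prod\pi_i^{K_i}/K_i!$. Moreover
$2J_i\pi_i/(K_i^22^iw)\ge e^{12}/2$. Therefore
\begin{equation}\label{eq:degree}
\Xi/C\ge e^{11K},\qquad \Theta\,\Xi/C\le4^{K+1}\cL^2S,\qquad S\ge e^{9K}.
\end{equation}

Let $\cF$ be the set of rationals in $[0,1)$ with denominator at most $Q$.
For integers $t$ put
$$
\kappa(t)=\frac{\mathbf 1_{1\le t\le H}}{H}\sum_{\phi\in\cF}\e(\phi t),
\qquad \psi(t)=\mathbf 1_{t=0}-\kappa(t).
$$
Thus $|\kappa|\le Z^{12}/L$ and $|\psi|\le1$. Let $\cE_g$ be the set of coprime
pairs $(c,c')$ with $gc,gc'\in\cC$. From now on,
$$
z^{1/30}\le M\le N,\qquad MN\le z,
$$
and a \emph{triple} means $(l,m,n)$ with $l\in\cQ$, $m\sim M$ and $n\sim N$.

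\begin{proposition}\label{prop:minor}
Let $g\le e^K$, and let $f,f'$ be complex functions on triples, bounded by~$1$.
Put $\Delta=cl(mn'-1)-c'l'(m'n-1)$. Then
$$
\sum_{(c,c')\in\cE_g}\ \sum_{\substack{(l,m,n),\,(l',m',n')\\ l\ne l'}}
f(l,m,n)f'(l',m',n')\,\psi(\Delta)~\ll~e^{-2K}SLMN .
$$
\end{proposition}

In the next two statements, $\xi$ is the Dirichlet convolution of two real
sequences bounded by~1 and supported on $m\sim M$ and $n\sim N$, respectively.
One of the two is assumed to equal $\mu$ on its interval.

\begin{proposition}\label{prop:major}
If $1\le c,c'\le Z$ are integers and $|\xi_1|\le|\xi|$, then
$$
\sum_{l,l'\in\cQ}\ \sum_{h,h'}\xi_1(h+1)\,\xi(h'+1)\,\kappa(clh-c'l'h')
~\ll~LMN/Z^2 .
$$
\end{proposition}

The propositions are proved in Sections~\ref{sec:minor} and~\ref{sec:major}.
We use them through the following consequence.

\begin{cor}\label{cor:square}
We have
$$
\sum_{h\ge1}\Bigl(\sum_{c\in\cC}\sum_{l\in\cQ}\xi(clh+1)\Bigr)^2
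~\ll~e^{-K/6}SLMN .
$$
\end{cor}

\begin{proof}
Expand the square. Since $\sum_k\xi(k)^2\ll\cL^3MN$, and each $k-1$ has
$O(\cL)$ prime factors, the terms in which the two primes from $\cQ$ coincide
contribute $O(Z^2\cL^4MN)$. This is acceptable.

Let $g$ be the greatest common divisor of the two members of $\cC$. If $g>e^K$,
they share at least $j=\lceil K/(2\log w)\rceil$ primes. The proportion of
$\cC_0$ sharing at least $j$ primes with a given member is at most
$(\sum K_i^2/\pi_i)^j/j!$. This is at most $e^{-K/5}$, because
$\log j!=(1/4+o(1))K$. Shiu's theorem~\cite{Shiu} gives
$$
\sum_{k\le4MN,\ k\equiv1\ (\mathrm{mod}\ cl)}\tau(k)^2\ll\frac{\cL^3MN}{CL}.
$$
By Cauchy's inequality, the terms with $g>e^K$ therefore contribute
$O(\cL^4e^{-K/5}SLMN)$.

Now fix $g\le e^K$. For $(c,c')\in\cE_g$ and $l\ne l'$, the pairs
$(k,k')=(gc'l'h+1,gclh+1)$ are exactly the solutions of
$$
cl(k-1)=c'l'(k'-1),\qquad k\equiv1\pmod g .
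$$
Write the congruence as the average of $\chi(k)$ over the characters modulo
$g$, and detect the equation by $\psi+\kappa$. With $k=mn'$ and $k'=m'n$, the
part containing $\psi$ has the form of Proposition~\ref{prop:minor}. In the
part containing $\kappa$ we may restore the terms $l=l'$, since $\kappa$
vanishes on multiples of $l$. That part is $O(LMN)$ by
Proposition~\ref{prop:major} with $\xi_1=\chi\xi$. Summing over $g$ gives
$O(e^{-K}SLMN)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:minor}}\label{sec:minor}

\paragraph{Step 1: removing bad triples.}
Call $(l,m,n)$ \emph{bad} if there is a nonzero $(u,s)\in\Z^2$ with
\begin{equation}\label{eq:bad}
|u|\le L^{1/4}M,\qquad |t|\le L^{1/4},\qquad\text{where }t=lms-nu .
\end{equation}
Here $u\ne0$, so we may take $u>0$ and $\gcd(u,s)=1$. Then
$1\le s\ll uN/(LM)$. Given $u,s,t$, the number $lm$ lies in one class modulo
$u$ and determines $n$, which leaves $O(\cL LM/u)$ triples. Hence there are
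$O(\cL L^{1/2}MN)$ bad triples.

Fix a bad triple, a vector as in~\eqref{eq:bad}, and $(c,c')$. For a solution
of $\Delta=0$ with $l'\ne l$, put $t'=c'l'm's-cn'u$. Then
$$
lm\,t'=c'l'm't-u(cl-c'l'),
$$
so $t'\ll ZL^{1/4}$. The equation $\Delta=0$ gives $l'\mid mn'-1$ and
$l\mid m'n-1$. The first relation shows that $l'\mid mt'+cu$.

This last integer is not zero. Otherwise $ct=m(cls+nt')$, and $|ct|<m$ forces
$cls+nt'=0$. As $l\nmid n$ and $|t'|<l$, we would get $t'=0$, and then $s=u=0$.
So there are $O(ZL^{1/4}\cL)$ possibilities for $l'$. Given $l'$, the equation
fixes $n'$ modulo $c'l'n/\gcd(clm,c'l'n)$. The greatest common divisor divides
the nonzero number $cl-c'l'\ll c'l'$, so there are $O(1)$ pairs $(m',n')$.
Altogether there are $O(Z^3\cL^2L^{3/4}MN)$ terms with $\Delta=0$ and
$(l,m,n)$ bad.

If $\kappa(\Delta)\ne0$, then $clm\,n'-c'n\,l'm'\ll ZL$. For fixed $(l,m,n)$ and
$(c,c')$, this has $O(ZL+\gcd(clm,c'n))$ solutions in the integers $n'$ and
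$l'm'$, and each of them gives $O(\cL)$ triples. The sum of $\gcd(lm,n)$ over
all triples is $O(\cL^2LMN)$. As $|\kappa|\le Z^{12}/L$, the terms with
$\kappa(\Delta)\ne0$ and $(l,m,n)$ bad contribute $O(Z^{16}L^{1/2}MN)$.

Both bounds are $O(LMN)$, and the same argument applies to $(l',m',n')$. We may
therefore assume that $f$ and $f'$ vanish on bad triples. A sum over $l\ne l'$
is four times the average, over all ordered partitions $\cQ=\cQ_1\cup\cQ_2$, of
the sum over $l\in\cQ_1$ and $l'\in\cQ_2$. So we fix one partition and restrict
$l$ and $l'$ in this way.

\paragraph{Step 2: padding and localizing.}
We may suppose that $\cE_g$ is nonempty. All $c,c'$ that occur have the same
type $(k_i)$, with $k_i\le K_i$, and satisfy $c,c'\sim C_1$, where $C_1=C/g$.
Let $\cB$ be the set of integers of type $(J_i+k_i)$. Its members are
$z^{o(1)}$, since $\sum J_i=o(J)$. Also
\begin{equation}\label{eq:B}
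\log\#\cB\le\sum_i(J_i+K_i)\log(e\pi_i/J_i)\le(\log2+o(1))J .
\end{equation}
For each $(c,c')$, the number of $D$ of type $(J_i)$ coprime to $cc'$ is
$\prod\binom{\pi_i-2k_i}{J_i}$. This is at least $\#\cB/\Theta$, because
$$
\binom{\pi_i}{J_i+k_i}\Big/\binom{\pi_i-2k_i}{J_i}
\le\frac{\pi_i^{2k_i}}{J_i^{k_i}(\pi_i/2)^{k_i}} .
$$
Repeat each term of our sum once for each such $D$, and divide the $D$ into
$O(\cL)$ ranges $D\sim D_0$. We shall show that each range contributes
\begin{equation}\label{eq:goal}
\ll e^K\cL^2(\Xi/C_1)^{1/2}\,\#\cB\,LMN .
\end{equation}
This suffices, since by~\eqref{eq:degree}
$$
\cL^3e^K\Theta\,(\Xi/C_1)^{1/2}\le\cL^3e^{-4K}\Theta\,\Xi/C\ll e^{-2K}S .
$$

Fix $D_0$, and put $Y=D_0C_1L$ and $U=YM$. Note that $Y=z^{o(1)}$. We consider
only those $B\in\cB$ with $Y/L<B\le4Y/L$. Call the pair $(B,B')$
\emph{adjacent} if it equals $(Dc,Dc')$ with $(c,c')\in\cE_g$ and $D\sim D_0$.
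The pair determines $D$, $c$ and $c'$. Given either member, the number of
choices for the other is at most $Z^2$. It is also at most
$\prod\binom{J_i+k_i}{k_i}\binom{\pi_i}{k_i}\le\Xi$.

To a quadruple $(B,l,m,n)$ attach the vector $\bv=(Blm,n)$. In each term of the
padded sum,
$$
\det(\bv,\bv')=D(\Delta+cl-c'l').
$$
If $\psi(\Delta)\ne0$, this is at most $10Y$ in absolute value, so the slopes of
$\bv$ and $\bv'$ differ by at most $10Y/U^2$. Classify the terms by the largest
multiple $\theta$ of $Y/U^2$ not exceeding the slope $n/(Blm)$ of $\bv$. There
are $O(MN)$ values of $\theta$, all of order $N/U$. In a nonzero term, both
vectors have slope within $11Y/U^2$ of $\theta$. So they lie in
$$
\cK_\theta=\{(y_1,y_2):\ |y_1|\le16U,\ |y_2-\theta y_1|\le200/M\},
$$
which has area $\asymp Y$.

\paragraph{Step 3: the matrix belonging to $\theta$.}
Take a reduced basis of $\Z^2$ for $\cK_\theta$. After reordering and changing
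signs, it forms the columns of a matrix $\gamma_\theta\in\mathrm{SL}_2(\Z)$
whose top row $\bu_\theta=(u_1,u_2)$ satisfies $|u_2|\le u_1$. By
Section~\ref{sec:lattices} there is a box
$\cX_\theta=[-X_1,X_1]\times[-X_2,X_2]$ with
$$
\cK_\theta\subset\gamma_\theta\cX_\theta\subset O(1)\cK_\theta .
$$
We take $X_1$ and $X_2$ to be powers of~2 comparable to the reciprocals of the
minima. Thus $X_1X_2\asymp Y$.

Now let $\cX$ be any one of these boxes, and let $\bu\in\Z^2$ be any vector
that is nonzero modulo each prime in $\cQ$ and in the $\cP_i$. The lattice
$$
\Gamma_B=\{\bx\in\Z^2:\ B\mid\bu\cdot\bx\}
$$
has index $B$; we define $\Gamma_D$ likewise. Call $B$ \emph{admissible} if
$\Gamma_B\cap L^{-4/5}\cX=\{0\}$. In that case the minima of $\Gamma_B$ for
$\cX$ satisfy $\lambda_1\ge L^{-4/5}$ and $\lambda_2\ll L^{-1/5}$.
Section~\ref{sec:lattices} then gives:
\begin{itemize}
\item[(i)] a coset of a sublattice of $\Gamma_B$ of index $k\le Z$ has $O(L/k)$
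points in $\cX$;
\item[(ii)] a sublattice of $\Gamma_B$ of index $l\in\cQ$ has $O(L^{4/5})$
points in $\cX$.
\end{itemize}

Define a matrix $T$ as follows. Its rows are the $(B,l,\bx)$ with $B$
admissible, $l\in\cQ_1$ and $0\ne\bx\in\Gamma_B\cap\cX$. Its columns
$(B',l',\bx')$ are defined in the same way, with $l'\in\cQ_2$. The entry is
$$
\psi\bigl(\det(\bx,\bx')/D-cl+c'l'\bigr)
$$
if $(B,B')=(Dc,Dc')$ is adjacent, and $0$ otherwise. The quotient is an integer
because $\bx,\bx'\in\Gamma_D$. Let $T^\circ(\cX,\bu)$ be the submatrix given by
$l\mid\bu\cdot\bx$ and $l'\mid\bu\cdot\bx'$. By (i), each row and each column
of $T$ has at most $L^3$ nonzero entries. By (i) and~\eqref{eq:B}, the numbers
of rows, of columns and of nonzero entries are all at most $e^J$.

Take $(\cX,\bu)=(\cX_\theta,\bu_\theta)$. Suppose that
$\bv=(Blm,n)\in\cK_\theta$ and that $(l,m,n)$ is not bad. Then $B$ is
admissible. Indeed, $\gamma_\theta$ would take a nonzero point of
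$\Gamma_B\cap L^{-4/5}\cX$ to a point $(Bu,s)$ of $O(L^{-4/5})\cK_\theta$. This
gives $u\ll L^{1/5}M$. Taking the determinant with $\bv$ gives
$lms-nu\ll L^{1/5}$, so the triple would be bad.

The substitution $\bx=\gamma_\theta^{-1}\bv$ therefore turns the contribution
of $\theta$ into a bilinear form with matrix $T^\circ(\cX_\theta,\bu_\theta)$.
Its two vectors are bounded by~1 and are supported on quadruples whose slope is
within $11Y/U^2$ of $\theta$. There are $O(\#\cB\,LMN)$ quadruples, and each
occurs for $O(1)$ values of $\theta$. Also, no $\theta$ contributes more than
$e^J$. So by Cauchy's inequality, \eqref{eq:goal} follows once we show that
\begin{equation}\label{eq:norm}
\|T^\circ(\cX_\theta,\bu_\theta)\|\ll e^K\cL^2(\Xi/C_1)^{1/2}
\end{equation}
for all but $O(e^{-2J}MN)$ values of $\theta$.

\paragraph{Step 4: the bound $\|T\|\ll L$.}
Put $\widehat\psi(\vartheta)=\sum_t\psi(t)\e(-\vartheta t)$. The points of $\cF$
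are $Q^{-2}$-spaced modulo~1, so those other than the one nearest to $\vartheta$
contribute $O(Q^4/H)$ in total. Hence $\widehat\psi\ll1$ everywhere, and
$\widehat\psi\ll1/Q$ within distance $Q/L$ of $\cF$ modulo~1.

Fix an adjacent pair $(Dc,Dc')$ of admissible numbers. Insert
$\psi(t)=\int_0^1\widehat\psi(\vartheta)\e(\vartheta t)\,d\vartheta$, and use
Cauchy's inequality and Parseval's identity in $l$ and $l'$. The corresponding
part of $T$ then has norm at most
$\sup_\vartheta|\widehat\psi(\vartheta)|\,\|E_\vartheta\|$, where
$$
E_\vartheta=\bigl(\e(\vartheta\det(\bx,\bx')/D)\bigr)_{\bx,\bx'\in\Gamma_D\cap\cX}.
$$
Since $c\,\Gamma_D\subset\Gamma_{Dc}$, the first minimum of $\Gamma_D$ is at
least $L^{-4/5}/Z$. So in a reduced basis of $\Gamma_D$ the coordinates satisfy
$|y_i|\le Y_i$, where $Y_1Y_2\ll ZL$ and $Y_i\ll ZL^{4/5}$. In particular
$\|E_\vartheta\|\ll ZL$ for all $\vartheta$.

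In these coordinates $\det(\bx,\bx')/D=\pm(y_1y_2'-y_2y_1')$. Thus
$E_\vartheta$ is a submatrix of a tensor product, and $\|E_\vartheta\|$ is at
most the squared norm of $(\e(\vartheta y_1y_2))_{|y_i|\le Y_i}$. Suppose that
$\vartheta$ is not within $Q/L$ of $\cF$. Dirichlet's theorem gives a reduced
fraction $a/k$ with $Q<k\le L/Q$ and $|\vartheta-a/k|\le k^{-2}$. Any
$\lfloor k/2\rfloor$ consecutive multiples of $\vartheta$ are $1/(2k)$-spaced
modulo~1, so the large sieve yields
$$
\|E_\vartheta\|\ll(Y_1+k)(1+Y_2/k)\ll ZL/Q .
$$
Hence each adjacent pair gives norm $O(ZL/Q)$. For fixed $(c,c')$, different
$D$ use disjoint rows and disjoint columns. Therefore $\|T\|\ll Z^3L/Q=L$.

\paragraph{Step 5: blocks.}
No row has $\bx\equiv0\pmod l$, since $\bx/l$ would violate admissibility. Let
the rows with a given $l$ form a family, and divide it into blocks according to
the line spanned by $\bx$ in $\F_l^2$. Do the same for the columns. We claim
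that in Lemma~\ref{lem:random} we can take
\begin{equation}\label{eq:blocks}
\rho_1^2\ll L\,\Xi/C_1,\qquad \rho_2\ll1 .
\end{equation}
Write $T=T_0-T_1$ according to $\psi=\mathbf 1_{t=0}-\kappa$. All the estimates
in this step hold equally with rows and columns interchanged.

By (i), the row sums of $T_1$ are $O(Z^{14}L)$. By (ii), its row sums within one
column block are $O(Z^{14}L^{-1/5})$. As $Z^{28}\le L^{1/5}$, Schur's test
gives~\eqref{eq:blocks} for $T_1$.

Now fix a row $(B,l,\bx)$ of $T_0$. Given $B'$, a nonzero entry requires
$\det(\bx,\bx')/D\equiv cl\pmod{c'}$, and $\bx'$ then determines $l'$. The left
side is a homomorphism from $\Gamma_{B'}$ to $\Z/c'\Z$, and $cl$ is a unit. So
the solutions, if there are any, form a coset of a sublattice of index $c'$.
By (i), the row sum is $O(\Xi L/C_1)$.

The row has at most one nonzero entry in each column block. To see this, let
$(B_j',l',\bx_j')$, $j=1,2$, be two such columns, with
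$(B,B_j')=(D_jc_j,D_jc_j')$. Then
$$
\det(\bx,\bx_j')=Bl-B_j'l'\equiv Bl\not\equiv0\pmod{l'} .
$$
The vectors $\bx_1'$ and $\bx_2'$ are proportional modulo $l'$, so they are
congruent. Put $\by=(\bx_1'-\bx_2')/l'\in\Z^2$. Since $c_j\bx_j'\in\Gamma_B$ and
$l'\nmid B$, we have $c_1c_2\by\in\Gamma_B\cap(2Z^2/L)\cX$. Admissibility gives
$\by=0$, and then $B_1'=B_2'$. Schur's test now gives~\eqref{eq:blocks} for
$T_0$, and hence for $T$.

\paragraph{Step 6: a random top row.}
Fix $\cX$. Suppose that the reductions of $\bu$ modulo the primes in $\cQ$ and
in the $\cP_i$ are independent and uniformly distributed nonzero vectors.
Condition on the reductions modulo the primes in the $\cP_i$, which fixes $T$.
For each $l$, the condition $l\mid\bu\cdot\bx$ selects one of $l+1$ lines
uniformly. Apply Lemma~\ref{lem:random} with $\delta=1/L$ and $\sigma=\cL^2$.
By Steps 4 and~5, outside an event of probability at most $3e^{2J-\cL^2}$,
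$$
\|T^\circ\|\le\rho:=A_1\cL^2(\Xi/C_1)^{1/2},
$$
where $A_1\ge1$ is a constant. In every case $\|T^\circ\|\le L^3$.

Put $\nu=\lceil4J/K\rceil$. Then $L^\nu\le w^{2000J}\le z^{2000\eps}$. So the
expectation of
$$
\Phi(\bu)=\tr\bigl((T^\circ T^{\circ*})^\nu\bigr)
$$
is at most $2e^J\rho^{2\nu}$.

\paragraph{Step 7: the actual top rows.}
Put $\lambda=e^{-J}Y^{-1/2}$. Discard those $\theta$ for which
$\lambda\cK_\theta$ contains a nonzero integer point $(y_1,y_2)$. For such a
point we may assume $0<y_1\ll\lambda U$. Since $\theta\asymp N/(YM)$ and
$N/Y\to\infty$, we have $1\le y_2\ll y_1N/U$. Each point accounts for
$O(\lambda U/y_1)$ values of $\theta$. So the number discarded is
$O(\lambda^2UN)=O(e^{-2J}MN)$.

For the remaining $\theta$, both minima of $\Z^2$ for $\cK_\theta$ lie between
$\lambda$ and $O(\lambda')$, where $\lambda'=e^JY^{-1/2}$. Hence only $O(J)$
boxes $\cX_\theta$ occur. The entries of $\gamma_\theta$ satisfy
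$u_i\ll\lambda'U$ and $s_i-\theta u_i\ll\lambda'/M=o(\theta)$. Thus
$\gamma_\theta$ lies in $\cG=\cG(U_1,N_1)$ for suitable
$$
U_1\asymp\lambda'U=Mz^{o(1)},\qquad N_1\asymp\lambda'N=Nz^{o(1)} .
$$
Moreover,
$$
1=u_1(s_2-\theta u_2)-u_2(s_1-\theta u_1)\ll u_1\lambda'/M ,
$$
whence $\theta-s_1/u_1\ll(\lambda'/M)^2=e^{2J}Y/U^2$. So each matrix arises from
$O(e^{2J})$ of the remaining values of $\theta$.

By Lemma~\ref{lem:rows}, $\#\cG\asymp e^{2J}MN$. Since $z^{1/30}\le M\le N$, the
error term in that lemma is $O(z^{-1/100}\#\cG)$. So for every $k$, the top row
of a random member of $\cG$ falls in each primitive class modulo $k$ with a
probability that is within $O(z^{-1/100})$ of the uniform one.

Expand $\Phi(\bu)$ as a sum over closed walks of length $2\nu$, and group the
walks by their sequence of pairs $(B_j,l_j)$. Consecutive $B_j$ are adjacent, so
there are at most $e^J(Z^2L)^{2\nu}$ groups. By (i), each group contributes at
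most $(O(L))^{2\nu}$. Its contribution, including the admissibility conditions,
depends only on $\bu$ modulo the least common multiple of the $B_jl_j$. This
modulus is squarefree and at most $Y(2ZL)^{2\nu}$. All three bounds are
$z^{O(\eps)}$. Consequently the mean of $\Phi$ over the top rows of $\cG$
differs from the expectation in Step~6 by $O(z^{O(\eps)-1/100})$. We now fix
$\eps$ so small that this is $o(1)$.

Since $\|T^\circ\|^{2\nu}\le\Phi$, the inequality $\|T^\circ\|>e^K\rho$ holds for
a proportion $O(e^{J-2K\nu})=O(e^{-7J})$ of $\cG$. Allowing for all the boxes,
it holds for $O(Je^{-3J}MN)$ of the remaining $\theta$. This
proves~\eqref{eq:norm}, and with it Proposition~\ref{prop:minor}.\qed

\subsection{Proof of Proposition~\ref{prop:major}}\label{sec:major}

Fix $\phi\in\cF$, with denominator $k\le Q$, and put
$$
\Sigma(v)=\sum_{\substack{l\in\cQ,\ h\ge1\\ c'lh\le v}}\xi(h+1)\e(-\phi c'lh),
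\qquad I=\int|\Sigma(v+H)-\Sigma(v)|^2\,dv .
$$
We have
$$
\sum_j\Bigl|\sum_{l\in\cQ,\ clh=j}\xi_1(h+1)\Bigr|^2\ll\cL^4LMN .
$$
By Cauchy's inequality, $\phi$ contributes $O(H^{-1}(\cL^4LMN\,I)^{1/2})$ to the
sum in the proposition. It is therefore enough to prove
\begin{equation}\label{eq:I}
I\ll\cL^3L^{14/5}MN ,
\end{equation}
for the total is then $O(Z^{12}\cL^4L^{9/10}MN)$, and $L^{1/10}=Z^{20}$.

We pass to multiplicative intervals by the device of Saffari and
Vaughan~\cite{SV}. Inserting $\Sigma(v+a)$ and averaging over $H\le a\le2H$ gives
$$
I\le\frac4H\int\!\!\int_0^{2H}|\Sigma(v+a)-\Sigma(v)|^2\,da\,dv .
$$
Only $v\asymp HW$ contribute, where $W=c'Q^2MN$. Substitute $v+a=ve^\delta$, so
that $\delta\ll1/W$, and apply Plancherel's theorem in $\log v$. This yields
$$
I\ll HW\int_{-\infty}^\infty
\Bigl|\sum_{b\bmod k}F_b(t)G_b(t)\Bigr|^2\frac{dt}{W^2+t^2},
$$
where
$$
F_b(t)=\sum_{\substack{l\in\cQ\\ l\equiv b\ (\mathrm{mod}\ k)}}l^{-it},\qquad
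G_b(t)=\sum_h\xi(h+1)\e(-\phi c'bh)h^{-it}.
$$

First let $|t|\le L^{1/10}$. In the convolution $\xi$, fix the variable not
carrying $\mu$, and split the other into classes modulo $k$.
Lemma~\ref{lem:QRH} and partial summation give
$$
G_b(t)\ll(1+|t|)\,k^2MNz^{-1/270}\ll MN/L .
$$
So this range contributes $O(HQ^2L^{1/10}MN)$.

For $L^{1/10}<|t|\le z^2$, Lemma~\ref{lem:QRH} with modulus $kk_0$ gives
$F_b(t)\ll L^{9/10}$. The mean value theorem for Dirichlet
polynomials~\cite[Theorem~9.1]{IK} gives
$$
\int_{-X}^X|G_b(t)|^2\,dt\ll X\cL^3MN\qquad(X\ge MN).
$$
So this range contributes $O(HQ^2L^{9/5}\cL^3MN)$. For $|t|>z^2$ we use the same
mean value with $|F_b|\le L$. As $z^2\ge LW$, the contribution is smaller.
Since $HQ^2=L$, we obtain~\eqref{eq:I}.\qed

\subsection{Ranks of the curves $\E_d$}

The following bound holds without the condition $d\in\cU_p$. As in~\cite{Ulm},
it comes from the orbits of Frobenius on characters.

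\begin{lemma}\label{lem:rank}
For every $d\ge1$,
$$
R_q(d)\le12\sum_{e\mid d,\ p\nmid e}\frac{e}{\ell_q(e)} .
$$
\end{lemma}

\begin{proof}
The map $(x,y)\mapsto(x^p,y^p)$ is an isogeny from $\E_d$ to $\E_{pd}$, so we may
assume that $p\nmid d$. The elliptic surface attached to $\E_e$ is nonconstant
and has height at most $\lceil e/6\rceil$. So its second Betti number is at most
$12e$, and by the Shioda--Tate formula the rank of $\E_e$ over
$\overline{\F}_q(t)$ is at most $12e$; see~\cite[Lecture~3]{Ulm2}.

The $d$th roots of unity $\zeta$ act on $V=\E_d(\overline{\F}_q(t))\otimes\Q$
through $t\mapsto\zeta t$. Write $V=\bigoplus_{e\mid d}V_e$, where
$V_e\otimes\mathbb C$ is the sum of the eigenspaces for the characters of order
$e$. These eigenspaces have equal dimension, since the representation is
rational. The $(d/e)$th roots of unity fix $V_e$. So $V_e$ comes from points
over $\overline{\F}_q(t^{d/e})$, and $\dim V_e\le12e$. The Frobenius
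automorphism of $\overline{\F}_q/\F_q$ permutes the eigenspaces in
$V_e\otimes\mathbb C$ in cycles of length $\ell_q(e)$. An invariant vector is
determined by one component from each cycle. Hence
$R_q(d)\le\sum_{e\mid d}\dim V_e/\ell_q(e)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Average}}

We first prove~\eqref{eq:upper}. We use Pomerance's
bound~\cite[Theorem~1]{Pom}, in the form for a general base given
in~\cite[Section~3]{PS}. If $x$ is large in terms of $q$, then for every $n$,
$$
\#\{e\le x:\ p\nmid e,\ \ell_q(e)=n\}\le x^{1-(3+\log_3x)/(2\log_2x)} .
$$
Lemma~\ref{lem:rank} now gives
$$
\frac1x\sum_{d\le x}R_q(d)\le12\sum_{e\le x,\ p\nmid e}\frac1{\ell_q(e)}
\le12(1+\log x)\,x^{1-(3+\log_3x)/(2\log_2x)},
$$
which implies~\eqref{eq:upper}.

For~\eqref{eq:lower} we insert Theorem~\ref{thm:Primes}, proved in the next
section, into Erd\H os's construction as used in~\cite{PS}. If $p=2$, take
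$k_0=8$ and $a_0=5$. If $p$ is odd, take $k_0=8p$, and let $a_0\equiv5\pmod8$ be
a quadratic nonresidue modulo $p$. By quadratic reciprocity, every prime
$r\equiv a_0\pmod{k_0}$ has $p^{(r-1)/2}\equiv-1\pmod r$, with $(r-1)/4$ odd. A
product of distinct such primes thus divides $p^{2n}+1$, where $n$ is the
product of the numbers $(r-1)/4$. So it lies in $\cU_p$.

Choose $z$ so that $y=y(z)$ equals $\sqrt{\log x}$, and put
$$
\eta=\frac{\log_2x}{\log z}\asymp\frac{(\log_3x)^4}{\log_2x\,\log_4x},\qquad
m=\left\lfloor\frac{\log x}{\log z}\right\rfloor .
$$
Let $\cR$ be the set of primes supplied by Theorem~\ref{thm:Primes}. The
products $d$ of $m$ distinct members of $\cR$ do not exceed $x$, and their
number is
$$
\binom{\#\cR}{m}\ge\left(\frac{z}{ym}\right)^m
\ge\frac xz\,(\log x)^{-3m/2}\ge2x^{1-2\eta}.
$$
So at least $x^{1-2\eta}$ of them are larger than $x^{1-2\eta}$.

The least common multiple of the numbers $r-1$, $r\in\cR$, is a product of at
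most $y$ prime powers, each at most $z$. Hence
$\ell_q(e)\le z^y\le x^{\eta/2}$ for every $e\mid d$, whichever power of $p$ the
number $q$ is. For the large products, \eqref{eq:Ulmer} gives
$$
R_q(d)\ge dx^{-\eta/2}-4\ge x^{1-3\eta}.
$$
The left side of~\eqref{eq:lower} is therefore at least $x^{1-5\eta}$.\qed

\section{Proof of Theorem~\ref{thm:Primes}}

Passing to a subprogression, we may assume that $k_0$ is even. Choose
$1\le b\le k_0$ with $bc\equiv a_0-1\pmod{k_0}$ for all $c\in\cC$. Define $u$
and $y$ by
$$
u=\left\lfloor\frac{K}{30\log\cL}\right\rfloor,\qquad y^u=\frac{z}{8k_0CL}.
$$
By~\eqref{eq:K}, $\log y\asymp(\log_2z)^2\sqrt{\log z/\log_3z}$. So $y\le y(z)$
for a suitable absolute $A_0$. Also $L=y^{o(1)}$.

Let $\cT$ be the set of primes $r\sim y/2$ with $r\equiv1\pmod{k_0}$. We have
$\#\cT\ge y/\cL$ and $\#\cQ\ge L/\cL$. Let $\cA$ be the multiset of the numbers
$$
k=b\,c\,l\,r_1\cdots r_u,\qquad c\in\cC,\quad l\in\cQ,\quad
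(r_1,\dots,r_u)\in\cT^u .
$$
Thus $\#\cA=\#\cC\,\#\cQ\,(\#\cT)^u$, and no number occurs more than $u!$ times.
Each $k\in\cA$ satisfies
$$
z^{1-o(1)}\le k\le z/2,\qquad P(k)\le y,\qquad k+1\equiv a_0\pmod{k_0}.
$$
We shall show that
\begin{equation}\label{eq:Lambda}
\sum_{k\in\cA}\Lambda(k+1)\ge\#\cA .
\end{equation}

Put $V=z^{1/30}$. Vaughan's identity~\cite[Section~13.4]{IK} states that for
$j>V$,
\begin{equation}\label{eq:Vaughan}
\Lambda(j)=\sum_{\substack{d\mid j\\ d\le V}}\mu(d)\log\frac jd
-\sum_{\substack{de\mid j\\ d,e\le V}}\mu(d)\Lambda(e)
+\sum_{\substack{mn=j\\ m,n>V}}\mu(m)\sum_{\substack{e\mid n\\ e>V}}\Lambda(e).
\end{equation}
For $j\le z$, the last term is $\cL$ times a sum of $O(\cL^2)$ convolutions $\xi$
to which Corollary~\ref{cor:square} applies. Let $F(h)$ be the number of ways to
write $h=r_1\cdots r_u$ with $r_i\in\cT$. Then
$$
\sum_hF(h)^2\le u!\,(\#\cT)^u\le\cL^{2u}(\#\cT)^{2u}y^{-u}
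\le e^{K/15}(\#\cT)^{2u}y^{-u}.
$$
Cauchy's inequality in $h$ and Corollary~\ref{cor:square} give
$$
\Bigl|\sum_{k\in\cA}\xi(k+1)\Bigr|^2
\ll e^{-K/10}(\#\cT)^{2u}(\#\cC)^2\frac{Lz}{Cy^u}
\ll e^{-K/10}\cL^2(\#\cA)^2 .
$$
So the last term of~\eqref{eq:Vaughan} contributes $o(\#\cA)$
to~\eqref{eq:Lambda}.

In the first term we may replace $\log(k+1)$ by $\log k$, at a cost of
$o(\#\cA)$. The moduli in the first two terms are at most $V^2$ and coprime to
$k_0$. We detect their dividing $k+1$ by Dirichlet characters. If $\chi$ is a
nonprincipal character to such a modulus, then its product with any character
modulo $k_0$ is nonprincipal. Lemma~\ref{lem:QRH} therefore gives
$$
\Bigl|\sum_{r\in\cT}\chi(r)\Bigr|\le y^{-1/10}\,\#\cT .
$$
Writing $\log k$ as the sum of the logarithms of its factors, we find that
$$
\Bigl|\sum_{k\in\cA}\chi(k)\Bigr|+\Bigl|\sum_{k\in\cA}\chi(k)\log k\Bigr|
\ll\cL\,y^{-(u-1)/10}\,\#\cA\ll z^{-1/11}\,\#\cA .
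$$
As $V^2=z^{1/15}$, the nonprincipal characters contribute $o(\#\cA)$ in all. For
each $k\in\cA$, the principal characters contribute
$$
\sum_{\substack{d\le V\\ \gcd(d,kk_0)=1}}\frac{\mu(d)\log(k/d)}{\varphi(d)}
-\sum_{\substack{d,e\le V\\ \gcd(de,kk_0)=1}}\frac{\mu(d)\Lambda(e)}{\varphi(de)} .
$$
By Lemma~\ref{lem:series} this is at least $1.3+o(1)$, uniformly in $k$. This
proves~\eqref{eq:Lambda}.

It follows that the number of distinct prime powers $k+1$ with $k\in\cA$ is at
least
$$
\frac{\#\cA}{u!\,\cL}\ge\frac{Ly^u}{\cL^{2u+2}}\ge\frac{z}{Ze^K}=\frac z{y^{o(1)}} .
$$
Only $O(\sqrt z)$ of them are not prime, and the theorem follows.\qed

\begin{rem}
The number $u$ is limited by the need for the saving in
Corollary~\ref{cor:square} to outweigh the factor $\cL^{2u}$. To reach the
exponent $1-O(\log_3x/\log_2x)$ in~\eqref{eq:lower} by this route, one would
need a saving of $\exp(c\sqrt{\log z\,\log_2z})$ for some $c>0$. We have not
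been able to prove such an estimate.
\end{rem}

\end{document}
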